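\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\veps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\title{The spectral type of heavy-tailed random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A symmetric random matrix with independent heavy-tailed entries converges locally to an operator on a Poisson tree, whose law is determined by a L\'evy measure $L$. We prove that, for every $L$, this operator almost surely has no singular continuous spectrum. The real line splits into two deterministic sets, one carrying purely absolutely continuous spectrum and the other pure point spectrum. No regularity of $L$ is assumed, so L\'evy matrices and Erd\H{o}s--R\'enyi graphs of any mean degree are both covered. When $L$ has infinite mass, we also prove that the limiting eigenvalue distribution is equivalent to Lebesgue measure, that small energies are always delocalized, and that all energies are delocalized if $\int_0^1\sqrt x\log(1/x)\,dL=\infty$. The proof combines a mass transport argument for the resolvent with a form of spectral averaging extracted from the fixed point equation.
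\end{abstract}

\section{Introduction}

A disordered medium is expected to carry two kinds of waves, localized and extended. In infinite volume they correspond to pure point and absolutely continuous spectrum. The spectral theorem leaves room for a third kind, singular continuous spectrum, and excluding it at all energies is difficult even on trees. For random Schr\"odinger operators on regular trees, Klein \cite{Kl} constructed extended states, and Aizenman and Warzel \cite{AW} gave nearly complementary criteria for the two phases; see \cite{AL} for large degrees. These criteria require the potential to have a density, and they are silent at the energies where a certain free energy takes its critical value.

Heavy-tailed matrices form a second family where the two phases coexist. For L\'evy matrices, whose entries have tail index $\alpha\in(0,2)$, a transition was predicted in \cite{CB,TBT}. Bordenave and Guionnet proved a form of localization at large energy for $\alpha<2/3$ \cite{BG1}, and of delocalization at small energy for $\alpha$ outside a countable set \cite{BG2}. Aggarwal, Lopatto and Yau \cite{ALY} obtained GOE statistics in the latter regime and for $\alpha>1$. Aggarwal, Bordenave and Lopatto \cite{ABL} located the transition for $\alpha$ near $0$ or $1$. These works rely on the exact scaling of stable laws. For the Erd\H{o}s--R\'enyi graph of mean degree $c$ there is no such structure. Its limiting eigenvalue distribution has a dense set of atoms \cite{Sa}, and a continuous part if and only if $c>1$ \cite{BSV}. The limiting tree has some absolutely continuous spectrum for large $c$ \cite{AB}; see also \cite{BO} for percolation on regular trees.

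Both models belong to a class indexed by a L\'evy measure $L$. The introduction of \cite{BG2} asks how $L$ governs the regularity of the limiting spectral measure and the nature of the spectrum. Our main result holds for every $L$. Informally, whenever the imaginary part of the resolvent vanishes on the real axis, the corresponding waves are square summable, even at critical energies. There is thus no third phase.

We turn to precise statements. Let $A_n$ be an $n\times n$ real symmetric matrix whose entries on and above the diagonal are independent copies of a variable $a_n$. We assume that $n\dP(a_n^2\in\cdot)$ converges vaguely on $(0,\infty]$ to a measure $L$ on $(0,\infty)$, and that $\limsup_n n\E[a_n^2;|a_n|\le\veps]\to0$ as $\veps\to0$. The possible limits are the measures with $\int 1\wedge x\,dL<\infty$. We write $c=L((0,\infty))\in[0,\infty]$. L\'evy matrices give $dL=\frac\alpha2x^{-1-\alpha/2}dx$, and Erd\H{o}s--R\'enyi graphs give $L=c\delta_1$.

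Let $T$ be the random tree with root $o$ in which, independently for each vertex, the weights $x_u$ of its children $u$ form a Poisson process of intensity $L$. Let $A$ be the symmetric operator on $\ell^2(T)$ with entry $\sqrt{x_u}$ between $u$ and its parent, and all other entries zero. We use the following facts from \cite{BCC,Ju}. Almost surely $A$ is essentially self-adjoint on finitely supported vectors. Its spectral measure $\mu_T$ at $\delta_o$ is the limit in law of the spectral measure of $A_n$ at $e_1$. The empirical eigenvalue distribution of $A_n$ converges in probability to $\mu_L=\E\mu_T$.

If $c\le1$ then $T$ is finite, so we assume $c>1$. For $c<\infty$, let $\Lambda$ be the countable set of reals which are, with positive probability, an eigenvalue of some finite tree with independent weights of law $L/c$. For $c=\infty$, set $\Lambda=\emptyset$. With $G(z)=\int(\lambda-z)^{-1}d\mu_T(\lambda)$, define the Borel set
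$$
\cE=\{E\in\R\setminus\Lambda:\ \Im G(E+i\eta)\text{ does not tend to $0$ in probability as }\eta\downarrow0\}.
$$

\begin{theorem}[Absence of singular continuous spectrum]\label{th:main}
For every L\'evy measure $L$, the following holds almost surely on the event that $T$ is infinite. The spectrum of $A$ is pure point on $\R\setminus\cE$. It is purely absolutely continuous on $\cE$, where $\mu_T$ has an almost everywhere positive density.
\end{theorem}

To our knowledge this is new both for L\'evy matrices and for Erd\H{o}s--R\'enyi graphs. The second theorem concerns measures of infinite mass, which may be purely atomic and arbitrarily lacunary.

\begin{theorem}[Density of states and delocalized energies]\label{th:inf}
Assume that $c=\infty$.
\begin{enumerate}
\item[(i)] The measure $\mu_L$ is equivalent to Lebesgue measure.
\item[(ii)] The set $\cE$ contains a neighborhood of $0$.
\item[(iii)] If $\int_0^1\sqrt x\log(1/x)\,dL(x)=\infty$, then $\cE=\R$.
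\end{enumerate}
\end{theorem}

For stable $L$, the density of $\mu_L$ was studied in \cite{BDG}, and the condition in (iii) reads $\alpha\ge1$, which is the range predicted in \cite{TBT}. Statement (ii) shows that the phenomenon found in \cite{BG2} occurs for every $L$ of infinite mass, with no exceptional parameter.

These results can be read on the eigenvectors of $A_n$. As in \cite{BG1,BG2}, let $P_I(k)$ be the average of $\langle u,e_k\rangle^2$ over an orthonormal family of eigenvectors $u$ spanning the spectral subspace of $A_n$ for an interval $I$. Thus $P_I$ is a probability vector with exchangeable coordinates.

\begin{cor}\label{cor:vec}
Assume that $c=\infty$ and let $I=[E-\eta,E+\eta]$. For almost every $E$, the variable $nP_I(1)$ converges in law as $n\to\infty$ and then $\eta\to0$. The limit is almost surely positive and has mean one if $E\in\cE$. It is zero otherwise.
\end{cor}

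In the first case the mass of $P_I$ is shared among all coordinates, and in the second it is carried by a vanishing fraction of them.

Several questions are left open. Our arguments use compactness and give no rate in $n$, unlike those of \cite{BG2}. They say nothing about local eigenvalue statistics. We do not prove that $\cE$ is an interval, nor the converse of (iii).

Section \ref{sec:out} reduces the proof to four propositions. They are proved in Sections \ref{sec:fp}, \ref{sec:av} and \ref{sec:main}, the last of which also concludes the proof of Theorem \ref{th:main}. Section \ref{sec:inf} treats Theorem \ref{th:inf} and Corollary \ref{cor:vec}.

\section{Outline of proof of Theorem \ref{th:main}}\label{sec:out}

\subsection{Connection with the resolvent}

Let $z=E+i\eta$ with $\eta>0$. For a vertex $v$, let $T_v$ be its tree of descendants and $G_v(z)$ the root entry of the resolvent of $T_v$. Set $Y_v=-1/G_v$ and $Z_v=x_vG_v$. We omit the index at the root. Schur's formula gives
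\begin{equation}\label{eq:rec}
Y=z+\sum_uZ_u,
\end{equation}
where $u$ runs over the children of $o$. The \emph{branches} $(x_u,T_u)$ at the root form a Poisson process of intensity $L\otimes\dP$. By Mecke's formula, summing over them amounts to attaching one extra independent branch to $T$. We also use the mass transport principle \cite{AlLy}: if $F\ge0$ is invariant under isomorphisms of weighted trees, then
\begin{equation}\label{eq:mtp}
\E\sum_vF(T,o,v)=\E\sum_vF(T,v,o).
\end{equation}
In particular, an almost sure property of the root holds almost surely at every vertex.

We recall some facts on the Stieltjes transform $m$ of a nonzero finite measure. The limit $m(E+i0)$ exists and is finite and nonzero for almost every $E$. The absolutely continuous part has density $\Im m(E+i0)/\pi$. The singular part is carried by the set where $\Im m(E+i\eta)\to\infty$. Finally, set
$$
\Gamma_T(E)=\lim_{\eta\downarrow0}\eta^{-1}\Im Y(E+i\eta)\in[1,\infty].
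$$
By the Aronszajn--Donoghue theorem \cite{SW}, the restriction of $\mu_T$ to $\{\Gamma_T<\infty\}$ is purely atomic.

Following Simon and Wolff \cite{SW}, we need two things: that $\Gamma_T(E)<\infty$ for almost every $E\notin\cE$, and that exceptional null sets of energies carry no spectrum. The latter usually comes from averaging over a potential with a density. Our model has no such potential, and we will average over a whole branch instead.

\subsection{The fixed point equations}

For $w$ in the closed upper half-plane, put $\wt w=\Re w+\sC\Im w$, where $\sC$ is a standard Cauchy variable, drawn afresh each time. As in Lloyd's model \cite{Ll}, the operation $w\mapsto\wt w$ commutes in law with sums, positive multiples and $w\mapsto-1/w$. Also, the density of $\wt w$ at $0$ is $\Im(-1/w)/\pi$. Conditionally on $T$ we therefore have the real equations
\begin{equation}\label{eq:real}
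\wt G\stackrel d=-1/\wt Y,\qquad \wt Y\stackrel d=\wt z+\sum_ux_u\wt G_u .
\end{equation}
If $c=\infty$, the series is summed by decreasing weights and converges in probability. By the density of a variable \emph{on an event} we mean the density of its law restricted to that event, without normalization.

Let $\dP_\infty$ be the law of $T$ conditioned to be infinite, and $t=t(z)$ a median of $\Im G(z)$ under $\dP_\infty$. Comparing $\Im G$ with a quantile is an idea used in \cite{ASW,AW}.

\begin{proposition}\label{pr:tight}
Let $E\notin\Lambda$. Under $\dP_\infty$, the variables $|G|$ and $\Im G/t$ are tight in $(0,\infty)$ as $\eta\to0$. If $c=\infty$, this holds uniformly over bounded $z$, and $H_a=\sum_{u:x_u\le a}x_u/\Im Y_u$ satisfies $tH_a\to0$ in probability as $a\to0$, uniformly in $z$.
\end{proposition}

Let $\cC_K$ be the event that $\Im Y\le Kt$ and that at least two children of the root satisfy $\Im Z_u\ge t/K$.

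\begin{proposition}\label{pr:low}
Let $E\notin\Lambda$. There is a sequence $\eta_n\to0$ with the following property. For every $R$ there are $K,\kappa>0$ such that, for $n$ large, the density of $\wt Y(E+i\eta_n)$ on $\cC_K$ is at least $\kappa$ on $[-R,R]$.
\end{proposition}

The next statement replaces spectral averaging. It matters that it holds for \emph{every} $E\in I\setminus\Lambda$ with the same set $\Omega$.

\begin{proposition}\label{pr:av}
Let $E_0\notin\Lambda$. There are an open interval $I\ni E_0$ and a set $\Omega$ of infinite branches, of finite positive $L\otimes\dP$-measure, such that the density $f_\Omega$ of $\wt Z(E+i\eta)$ on $\Omega$ satisfies
$$
\liminf_{\eta\downarrow0}\|f_\Omega\|_\infty<\infty\qquad\text{for all }E\in I\setminus\Lambda.
$$
If $c=\infty$, one can take $I=\R$ and $\Omega$ of arbitrarily large measure.
\end{proposition}

\begin{proposition}\label{pr:l2}
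For almost every $E\notin\cE$, we have $\Gamma_T(E)<\infty$ almost surely.
\end{proposition}

The last proposition is the heart of the matter. Each vertex $v$ sends the mass $\Im(A-z)^{-1}_{vv}$ to the few vertices at which the vector $(A-z)^{-1}\delta_v$ splits into two substantial parts. When the root is resonant, it receives from every nearby $v$ a mass proportional to the square of the wave at $v$. By \eqref{eq:mtp}, these squares must be summable.

\section{Analysis of the limiting fixed point equation}\label{sec:fp}

Throughout, $C$ denotes constants that do not depend on $\eta$ or $n$.

\subsection{Tightness for infinite $L$}

Let $\xi_q\in(0,\infty)$ be the sum of the points of a Poisson process of intensity $qL$. Mecke's formula gives $q\int\E[x/(x+\xi_q)]\,dL(x)=1$, whence
\begin{equation}\label{eq:xi}
\int\E[1\wedge(x/\xi_q)]\,dL(x)\le2/q.
\end{equation}
We also use the classical concentration inequality \cite{Es}: an infinitely divisible variable $S$ with L\'evy measure $\lambda$ satisfies
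\begin{equation}\label{eq:conc}
\sup_y\dP(|S-y|\le r)\le C\,\lambda(\{|\sigma|\ge r\})^{-1/2}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{pr:tight} for $c=\infty$]
Suppose that $\dP(|\wt G(z_n)|\ge n)\ge p>0$ for some sequence $z_n$. For $n\ge1/a$, the terms of modulus at least $1$ in \eqref{eq:real} have intensity at least $pL([a,\infty))$. Then \eqref{eq:conc} gives $p\le\dP(|\wt Y|\le1)\le C(pL([a,\infty)))^{-1/2}$, which is false for small $a$. Hence $\wt G$ is tight. So is $G$, because $\dP(|\wt w|\ge|w|)\ge1/2$.

Let $t_\veps$ be a $(1-\veps)$-quantile of $\Im G$. Keeping only the children with $\Im G_u\ge t_\veps$ shows that $\Im Y$ stochastically dominates $t_\veps\xi_\veps$. Therefore
$$
\E[1\wedge t_\veps H_a]\le\int_{x\le a}\E[1\wedge(x/\xi_\veps)]\,dL(x),
$$
which tends to $0$ with $a$ by \eqref{eq:xi}. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
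\Big|\sum_{x_u\le a}Z_u\Big|^2\le H_a\sum_ux_u|G_u|^2\Im Y_u\le H_a\Im Y=H_a|Y|^2\Im G.
\end{equation}
For small $a$, with probability at least $1-2\veps$ we have $\Im G\le t_\veps$ and $t_\veps H_a\le1/4$. On this event $|Y|\le2|z+\sum_{x_u>a}Z_u|$. Thus $Y$ is tight.

Since $\Im G=\Im Y/|Y|^2$, it follows that $t_\veps/\Im G$ is tight for each $\veps$. For $\veps=1/2$ this is the tightness of $t/\Im G$. For general $\veps$ it gives $t_\veps\le C_\veps t$, that is, the tightness of $\Im G/t$.
\end{proof}

\subsection{Tightness for finite $L$}\label{sub:fin}

Let $1<c<\infty$. Call a child finite or infinite according to its subtree. The two kinds form independent Poisson processes. Let $V_v(z)$ be the sum of $Z_u$ over the finite children of $v$. In an infinite branch, follow the infinite line of descent down to the first vertex $b$ having $N\ge2$ infinite children. Then
\begin{equation}\label{eq:red}
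Z=M(\Sigma),\qquad\Sigma=Z_1+\dots+Z_N,
\end{equation}
where $M=M_z$ is the composition of the maps $\sigma\mapsto-x_v/(\sigma+z+V_v(z))$ along the path. The $Z_i$ are independent copies of $Z$, and $M$, $N$, $(Z_i)$ are independent. Iterating gives a Galton--Watson tree with offspring $N$, the \emph{reduced tree}, whose vertices carry variables $M_v,\Sigma_v,Z_v$.

Let $E\notin\Lambda$, and note that $0\in\Lambda$. Almost surely, no finite subtree of $T$ has the eigenvalue $E$. We record three facts.
\begin{itemize}
\item[(a)] As $z\to E$, $M_z$ converges to a real M\"obius map $M$ with $M(\infty)\ne\infty$.
\item[(b)] If \eqref{eq:red} is run at $z=E$ on a finite part of the reduced tree, with $\Sigma_u=\infty$ where it is stopped, then all the values $Z_v$ are finite. Indeed, they are multiples of resolvent entries of finite subtrees.
\item[(c)] We have $M(\sigma)=M_0(\sigma+V_b(E))$ with $V_b(E)$ independent of $M_0$. This compound Poisson variable is not finitely supported, since a leaf of weight $x$ contributes $-x/E$ to it.
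\end{itemize}

\begin{proof}[Proof of Proposition \ref{pr:tight} for $c<\infty$]
Let $\eta_n\to0$ and $\iota(w)=\Im w/(1+|w|^2)$. Put $q=1/(2+2\E N)$, let $s_n$ be a $q$-quantile of $\iota(Z)$, and set $W_v=\iota(Z_v)/s_n$. Along a subsequence, the reduced tree with its marks $(M_v,\Sigma_v,Z_v,W_v)$ converges in law, where $\Sigma_v,Z_v\in\C\cup\{\infty\}$ and $W_v\in[0,\infty]$. We may assume that the convergence is almost sure, and we keep the same letters for the limit. The marked subtrees of the children of $v$ remain independent copies of the whole, independent of $M_v$ and of their number. Moreover $\dP(W<1)\le q\le\dP(W\le1)$.

It suffices to show that $Z\ne\infty$ and $0<W<\infty$ almost surely. The tightness of $1/G$ then follows from \eqref{eq:rec}.

\paragraph{Step 1: two inequalities.}
Normalize $M$ to have determinant one. The Schwarz--Pick lemma gives $\iota(M\sigma)\ge\iota(\sigma)/\|M\|^2$. Hence, for some random $\gamma_v>0$ and with the convention $\infty\cdot0=0$,
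\begin{align}
\Sigma_v\ne\infty&\ \Longrightarrow\ W_v\ge\gamma_v(1+|Z_u|^2)W_u\ \text{ for every child }u,\label{eq:i1}\\
\Sigma_v=\infty&\ \Longrightarrow\ W_v\ge\gamma_v\min\{W_u:u\text{ a child},\ Z_u=\infty\}.\label{eq:i2}
\end{align}
The first follows from $\Im\Sigma_v\ge\Im Z_u$ before the limit. For the second, let $U\ne\emptyset$ be the set of children with $Z_u=\infty$. For large $n$, the Cauchy--Schwarz inequality gives
$$
\frac1{\iota(\Sigma_v)}\le2\,\frac{|\sum_UZ_u|^2}{\sum_U\Im Z_u}\le2\sum_U\frac1{\iota(Z_u)}.
$$

\paragraph{Step 2: $W>0$.}
Let $p=\dP(W=0)$ and $r=\dP(W=0,Z=\infty)$. By (a), $Z_v=\infty$ forces $\Sigma_v\ne\infty$, so \eqref{eq:i1} gives $r\le p^2$. Then \eqref{eq:i1} and \eqref{eq:i2} give $p\le p^2+r\E N\le(1+\E N)p^2$. As $p\le q$, we get $p=0$.

\paragraph{Step 3: clusters.}
If $\Sigma_v\ne\infty$, the \emph{cluster} of $v$ consists of $v$ and the descendants joined to it through vertices with $\Sigma\ne\infty$. Let $\cA_v$ be the event that $\Sigma_v\ne\infty$ and that $Z_u\ne\infty$ for every child $u$ of every vertex of the cluster. By \eqref{eq:i1} and Step 2, $\{W_v<\infty,\Sigma_v\ne\infty\}\subset\cA_v$. We claim that
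\begin{equation}\label{eq:nores}
\dP(\cA_v,\ Z_v=\infty)=0.
\end{equation}
For finite clusters this is (b). Let $\cA^\infty_v\subset\cA_v$ be the event that the cluster is infinite. Let $\pi$ be the law of $Z_v$ on $\cA^\infty_v$ and $\pi'$ its restriction to $\C$, with masses $p_1$ and $p'$. Suppose that $p_1>p'$.

The event $\cA_v^\infty$ says that every child $u$ has $Z_u\ne\infty$ and satisfies $\Sigma_u=\infty$ or $\cA_u$, and that at least one satisfies $\cA_u^\infty$. In particular $p'>0$. Singling out the first child of the last kind gives
$$
\pi/p_1=(\pi'/p')\cK,\qquad \cK f(y)=\E f(M(y+S)),
$$
where $S\in\C$ is independent of $M$. The Markov chain with kernel $\cK$ started from $\pi'/p'$ thus avoids $\infty$ for $j$ steps with probability $(p'/p_1)^j$. It hits $\infty$ almost surely, so $\sum_{j\ge1}\cK^j\IND_{\{\infty\}}\ge1$ holds $\pi'$-almost everywhere.

We show below that $\|\cK^2\|<1$ on $\ell^2(\C\cup\{\infty\})$, taken with counting measure. The last sum then belongs to $\ell^2$, so $\pi'$ and $\pi$ are finitely supported. This contradicts (c) and proves \eqref{eq:nores}.

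The operator $\cK$ is an average of unitaries. Write $\tau_sf(y)=f(y+s)$, $Q_s=(1+\tau_s)/2$ and $J_xf(y)=f(-x/y)$. With positive probability, $b$ is the top of its branch and has either no finite child or a single one which is a leaf. So $\cK$ has a convex component $\E[\tau_{S+E}Q_sJ_x]$, with $x$ and $|s|$ in a compact subset of $(0,\infty)$. As translations commute, it suffices to bound $\|Q_sJ_xQ_{s'}\|$ away from $1$ for such parameters.

Otherwise there are unit vectors $f_k$ such that $f_k$ is asymptotically invariant under $\tau_{s'}$ and $J_xf_k$ under $\tau_s$, with parameters that may depend on $k$. A bounded set has arbitrarily many disjoint translates, so both vectors have vanishing mass on bounded sets. Then $f_k$ has vanishing mass on $\{|y|\le1\}$ and on its complement, which is absurd.

\paragraph{Step 4: conclusion.}
By \eqref{eq:nores}, $W_v<\infty$ implies $Z_v\ne\infty$. By \eqref{eq:i2} it then implies $\Sigma_v\ne\infty$, and by \eqref{eq:i1} all children have $W_u<\infty$. Hence $q\le\dP(W<\infty)\le\dP(W<\infty)^2$, and $W<\infty$ almost surely.
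\end{proof}

\subsection{Absolute continuity of fixed points}

We write $B(y,\delta)=[y-\delta,y+\delta]$, and $x\cdot\nu$ for the image of $\nu$ under multiplication by $x$.

\begin{proposition}\label{pr:ac}
Let $\nu_n$ be absolutely continuous probability measures on $\R$ converging weakly to a non-atomic probability measure $\nu$. Assume that $\nu_n$ is the law of
$$
X=M_n(x_nX_1+x_n'X_2),
$$
where $X_1,X_2$ have law $\nu_n$, and $X_1$, $X_2$ and $(M_n,x_n,x_n')\in\mathrm{SL}_2(\R)\times(0,\infty)^2$ are independent. Assume that this triple converges in law to $(M,x,x')$, with $M(\infty)\ne\infty$ almost surely. Then $\nu$ is absolutely continuous and $\nu_n\to\nu$ in total variation.
\end{proposition}

We need two lemmas. The second is a variant of Weil's converse to Haar's theorem \cite{We}. The way we reach its hypothesis is modelled on Ledrappier's relation between entropy and dimension \cite{Le}.

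\begin{lem}\label{le:dist}
If $F\in\mathrm{SL}_2(\R)$ has entries bounded by $K$, then for all probability measures $\nu,\rho$ and all $\delta>0$,
$$
\int_{[-K,K]}\frac{\rho(B(Fy,\delta))}{\nu(B(y,\delta))}\,d\nu(y)\le C_K.
$$
\end{lem}

\begin{proof}
On $[-K,K]$ we have $|Fy-Fy'|\ge|y-y'|/C_K$. For each $\sigma$, the set of $y\in[-K,K]$ with $|Fy-\sigma|\le\delta$ is thus covered by $C_K$ intervals of length $\delta$. On each of them, the $\nu$-integral of $1/\nu(B(y,\delta))$ is at most $1$. Now integrate in $\sigma$ against $\rho$.
\end{proof}

\begin{lem}\label{le:weil}
Let $\nu_1,\nu_2$ be non-atomic probability measures and $\rho$ a finite measure on $\R$. Assume that $\delta_y*\nu_1\ll\rho$ for $\nu_2$-almost every $y$, and that $\delta_y*\nu_2\ll\rho$ for $\nu_1$-almost every $y$. Then $\nu_1$ is absolutely continuous.
\end{lem}

\begin{proof}
Let $d_i(h)\in[0,1]$ be the total variation distance between $\nu_i$ and $\delta_h*\nu_i$, and let $d=d_1\vee d_2$. These functions are even, subadditive and lower semicontinuous. They vanish only at $0$ and tend to $1$ at infinity. We view them as translation invariant metrics.

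Since $L^1(\rho)$ is separable, there is a Borel set $U$ with $\nu_2(U)>3/4$ which is totally bounded for $d_1$. If $d_2(h)\le1/2$, then $U$ meets $U+h$. So $\{d_2\le1/2\}\subset U-U$ is totally bounded for $d_1$. The same holds with the indices exchanged. Hence the compact set $B=\{d\le1/2\}$ is totally bounded for $d$.

If $h_k\in B$ and $h_k\to0$, then $d(h_k)\to0$. Indeed, we may assume that the sequence is $d$-Cauchy, and $d(h_k)\le\liminf_ld(h_k-h_l)$. It remains to show that $B$ is a neighborhood of $0$, since a measure on which translation is continuous in total variation is absolutely continuous.

As $U$ is infinite, so is $\{d_1\le\veps\}$ for each $\veps\le1/2$. This set is totally bounded for $d_2$, so it contains two distinct points whose difference $h$ has $d(h)\le2\veps$. We obtain $h_k>0$ with $d(h_k)\to0$, and therefore $h_k\to0$. Let $j_k$ be maximal such that $h_k,2h_k,\dots,j_kh_k\in B$. Then $d(j_kh_k)>1/2-d(h_k)$, so $j_kh_k$ stays away from $0$. Being closed and symmetric, $B$ contains an interval around $0$.
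\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:ac}]
We may assume that the triples converge almost surely. The measure $\nu_\infty=\nu$ satisfies the limiting equation. Put $h_{n,\delta}(y)=\nu_n(B(y,\delta))/(2\delta)$, and let $m_n(\delta)$ be the smallest median of $h_{n,\delta}(X)$.

\paragraph{Step 1: the ratios $h_{n,\delta}(X)/m_n(\delta)$ are tight in $(0,\infty)$, uniformly in $n\le\infty$ and $\delta$.}
We have $X=F(X_1)$, where $F(y)=M_n(x_ny+x_n'X_2)$ is independent of $X_1$ and belongs to a tight family. The same holds for $X_2$. Fix $\gamma<1/2$. By Lemma \ref{le:dist}, there is $C$ such that $\dP(h(X)>Ch(X_i))\le\gamma/8$ for $i=1,2$, where $h=h_{n,\delta}$. The tail $u(s)=\dP(h(X)>s)$ therefore satisfies
$$
u(Cs)\le u(s)^2+\gamma/4.
$$
The map $u\mapsto u^2+\gamma/4$ lowers each $u\in[\gamma,1-\gamma]$ by at least $\gamma/4$. So for $k=\lceil4/\gamma\rceil$, $u(s)\le1-\gamma$ implies $u(C^ks)\le\gamma$. With $m=m_n(\delta)$, this gives $u(C^km)\le\gamma$ and $u(C^{-k}m/2)>1-\gamma$.

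\paragraph{Step 2: $\nu$ is absolutely continuous.}
Take $n=\infty$, and let $\nu_F$ be the image of $\nu$ under $F$. By Lemma \ref{le:dist}, $\nu_F(B(X,\delta))/\nu(B(X_1,\delta))$ is bounded in probability. By Step 1, so is $\nu(B(X_1,\delta))/\nu(B(X,\delta))$. Hence $\nu_F(B(X,\delta))/\nu(B(X,\delta))$ is bounded in probability as $\delta\to0$. Given $F$, the variable $X$ has law $\nu_F$, so the differentiation theorem gives $\nu_F\ll\nu$ almost surely. The same holds with $X_1$ and $X_2$ exchanged. For a typical triple, Lemma \ref{le:weil} then applies to $x\cdot\nu$, $x'\cdot\nu$ and the image of $\nu$ under $M^{-1}$.

\paragraph{Step 3: Fourier decay.}
Let $h_{n,0}$ be the density of $\nu_n$. Let $\varphi$ be a probability density with Fourier transform supported in $[-1,1]$, and $\varphi_\delta$ its dilation by $\delta$, with $\varphi_0$ the Dirac mass. Put $\rho_n=(x_n\cdot\nu_n)*(x_n'\cdot\nu_n)$ and $\rho=(x\cdot\nu)*(x'\cdot\nu)$. We claim that if $\delta_n\in[0,1]$ and $h_{n,\delta_n}(X)$ is bounded in probability, then almost surely
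\begin{equation}\label{eq:l1}
\|(\rho_n-\rho)*\varphi_{\delta_n}\|_1\to0.
\end{equation}

Fix $\veps>0$. Let $\alpha_n$ be the restriction of $\nu_n$ to $\{h_{n,\delta_n}\le s\}$, with $s$ so large that its mass exceeds $1-\veps$. Intervals of length $\delta_n$ have $\alpha_n$-mass at most $2s\delta_n$. Testing $\alpha_n\otimes\alpha_n$ against a Fej\'er kernel, or using Plancherel's identity if $\delta_n=0$, gives for every $R$
\begin{equation}\label{eq:en}
\int_{|\omega|\le R/\delta_n}|\widehat\alpha_n(\omega)|^2d\omega\le C_Rs.
\end{equation}

Write $M_n(\sigma)=a-b/(\sigma-p)$ and $\Sigma=x_nX_1+x_n'X_2$. There is $K$ such that, for large $n$ and with probability at least $1-\veps$, this representation is valid, $x_n,x_n',b\in[1/K,K]$ and $2/K\le|\Sigma-p|\le K/2$. Let $\chi$ be a smooth cutoff equal to $1$ on the latter range and supported in $\{1/K\le|\sigma|\le K\}$.

For $|\xi|\ge1$, consider the Fourier transform of $\chi(\sigma)e^{-i\xi b/\sigma}$. By van der Corput's lemma it is $O(|\xi|^{-1/2})$. By two integrations by parts it is $O(\omega^{-2})$ at frequencies $|\omega|\ge2K^3|\xi|$. We replace $\nu_n$ by $\alpha_n$ in both variables, and use Fourier inversion, the Cauchy--Schwarz inequality and \eqref{eq:en}. This gives
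$$
|\widehat\nu_n(\xi)|\le3\veps+C_{\veps,R}|\xi|^{-1/2}\qquad\text{for }1\le|\xi|\le R/\delta_n.
$$
By weak convergence and Step 2, it follows that $\widehat\nu_n-\widehat\nu\to0$ uniformly on $\{|\xi|\le R/\delta_n\}$, for every $R$.

By \eqref{eq:en} again, $(x_n\cdot\alpha_n)*(x_n'\cdot(\nu_n-\nu))*\varphi_{\delta_n}$ tends to $0$ in $L^2$, and hence in $L^1$ by tightness. Replacing $\alpha_n$ by $\nu_n$ costs at most $2\veps$. Finally $(x_n\cdot\nu_n)*(x_n'\cdot\nu)\to\rho$ in $L^1$, because $\nu$ is absolutely continuous. This proves \eqref{eq:l1}.

\paragraph{Step 4: continuity in the scale.}
We show that there is $s_0\ge1$ such that, whenever $\delta_n\in(0,1]$ and $m_n(\delta_n)$ is bounded, $m_n(\delta_n)\le s_0$ for large $n$. By Step 1, \eqref{eq:l1} holds for such a sequence.

The set $U_n=\{h_{n,\delta_n}>s_0\}$ is covered by at most $1/(2s_0\delta_n)$ intervals of length $4\delta_n$. Let $\zeta$ be independent with density $\varphi$. Choose $K$ which bounds $|\Sigma|$, $|\zeta|$ and the entries of $M_n$ with probability at least $3/4$. On this event, $X\in U_n$ forces $\Sigma+\delta_n\zeta$ into a set which depends only on $M_n$ and has Lebesgue measure at most $C_K/s_0$. By \eqref{eq:l1},
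$$
\limsup_n\dP(X\in U_n)\le\tfrac14+\E\sup_{|U|\le C_K/s_0}\rho(U).
$$
This is less than $1/2$ for large $s_0$, independently of the sequence $\delta_n$. The same reasoning applies along subsequences.

Now $m_n(1)\le1$ and $m_n(\delta/2)\le2m_n(\delta)$. If $m_n$ exceeded $s_0$ at some dyadic scale for infinitely many $n$, the largest such scale would contradict the above. So for large $n$, $m_n\le s_0$ at all dyadic scales. By Step 1 and Lebesgue differentiation, $h_{n,0}(X)$ is bounded in probability. Then \eqref{eq:l1} with $\delta_n=0$ gives $\rho_n\to\rho$ in $L^1$. Taking images under $M_n$ and averaging concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{pr:low}}\label{sub:low}

If $c=\infty$, let $\nu_n$ be the law of $\wt G$. If $c<\infty$, let it be the law of $\wt Z$ for an infinite branch. By Proposition \ref{pr:tight}, we can choose $\eta_n\to0$ so that $\nu_n$ converges weakly to some $\nu$. We check that Proposition \ref{pr:ac} applies along a subsequence.

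For $c=\infty$, take as $X_1,X_2$ the variables $\wt G_u$ of the two children of largest weight, and put all other terms of \eqref{eq:real} into $M_n$. Since $\nu(\{0\})=0$ and $L$ is infinite, \eqref{eq:conc} shows that the limit of $\wt Y$ has no atom. So $\nu$ has none.

For $c<\infty$, use \eqref{eq:red} with each $z+V_v(z)$ replaced by its tilde version. Take $x_n=x_n'=1$ and put $\wt Z_3,\dots,\wt Z_N$ into $M_n$. If $\nu$ had an atom, let $y$ be one of maximal mass. The limiting equation would force $M_0^{-1}(y)-V_b(E)-X_2-\dots-X_N$ to lie almost surely in the finite set of maximal atoms. This contradicts (c).

Hence, in both cases,
\begin{equation}\label{eq:tv}
\nu_n\to\nu\text{ in total variation, and $\nu$ is absolutely continuous.}
\end{equation}

Call a child \emph{strong} if it is infinite (when $c<\infty$), or if its weight lies in a fixed compact interval of positive $L$-measure (when $c=\infty$). Write $Y=Y^\circ+\sum_{\text{strong}}Z_u$. The variable $Y^\circ$ is independent of the strong children, and both $Y^\circ$ and $\Im Y^\circ/t$ are tight. For $c<\infty$ this uses $\Im Y^\circ=O(\eta)$ and $\Im G\ge\eta|G|^2$.

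By \eqref{eq:tv}, the intensity $\beta_n$ of the strong terms $\wt Z_u$ converges in $L^1$ to a function $\beta$. This function charges both half-lines. Indeed, if it charged only one, then many strong children would give the limit of $\wt Y$ that sign with positive probability, and its negative inverse would have the other sign.

Put $\beta_0=\beta\wedge1$. The continuous function $\beta_0*\beta_0$ is positive on open intervals $I_+\subset(0,\infty)$ and $I_-\subset(-\infty,0)$. The sums of $j\ge1$ copies of $I_+$ and $k\ge1$ copies of $I_-$ cover $\R$. So for every $R'$ there is $k_0$ such that $\sum_{k=2}^{k_0}\beta_0^{*k}$ is bounded below on $[-R',R']$.

Let $\beta_n^K$ be the intensity restricted to children with $\Im Z_u\in[t/K,Kt]$. For $K$ and $n$ large, $\beta_n^K\wedge\beta_0$ is as close as we like to $\beta_0$ in $L^1$. As both are bounded by $1$, their convolution powers of orders $2,\dots,k_0$ are uniformly close. We now restrict to the event that there are between $2$ and $k_0$ strong children, all of this kind, and that $|\wt Y^\circ|\le R'-R$ and $\Im Y^\circ\le Kt$. For $R'$ and then $K$ large, this gives the proposition with the event $\cC_{(k_0+1)K}$.\qed

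\medskip
When $c=\infty$ we can say more. The lower bound on $[-1,1]$ shows that $\wt G$ has density at least $\kappa/y^2$ for $|y|\ge1$. Considering the event of a single strong child, we see that $\wt Y$ has density at least $\kappa'/\sigma^2$ for large $|\sigma|$. The Cauchy law is invariant under $\sigma\mapsto-1/\sigma$. So for some new $\kappa>0$ and all large $n$,
\begin{equation}\label{eq:cauchy}
\nu_n\ge\kappa\cdot(\text{standard Cauchy law}).
\end{equation}

\section{Spectral averaging: proof of Proposition \ref{pr:av}}\label{sec:av}

In both cases we define $\Omega$ recursively, derive an inequality for the supremum $D$ of a density, and absorb $D$. For each $E$ we work along the sequence $\eta_n$ of Subsection \ref{sub:low}.

\subsection{Infinite $L$}

\paragraph{Step 1: the event.}
Choose $a_0\le a_1$ such that $L((a_1,\infty))\le1/4$ and $c_0=L([a_0,\infty))$ satisfies $(c_0+3)e^{-c_0/2}\le1/4$. Given a set $\Omega_0$ of trees, let $\cR_x$ be the set of trees whose root has a child of weight at least $x\wedge a_0$ with subtree in $\Omega_0$. Let $\Omega_0$ be the largest set such that every $T\in\Omega_0$ satisfies
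$$
T\in\cR_{a_0},\qquad x_u\le a_1\text{ and }T_u\in\cR_{x_u}\text{ for every child $u$ of the root}.
$$
It is the decreasing limit obtained by iterating this definition from the set of all trees. If one iterate has probability at least $1/2$, the next fails with probability at most
$$
e^{-c_0/2}+\tfrac14+\int e^{-L([x\wedge a_0,\infty))/2}\,dL(x)\le\tfrac14+(c_0+3)e^{-c_0/2}\le\tfrac12 .
$$
So $\dP(\Omega_0)\ge1/2$.

Let $g$ be the density of $\wt Y$ on $\Omega_0$. The density of $\wt G$ on $\Omega_0$ has supremum $D=\sup_\sigma\sigma^2g(\sigma)$. It is finite, being at most $C\E[1+|Y|^2;\Omega_0]/\eta$. It suffices to bound $D$ uniformly in $n$, for then $\Omega=[a,b]\times\Omega_0$ is suitable for any $0<a<b$ with $L([a,b])>0$.

\paragraph{Step 2: bounds in supremum norm.}
Let $g_x$ be the density of $\wt Y$ on $\cR_x$. Color the children with two colors at random. At the cost of a factor $2$, we may assume that the child required by $\cR_x$ has the first color. On this event, the sum of the terms of the first color has density at most $2D/(x\wedge a_0)$. By \eqref{eq:cauchy} and the stability of the Cauchy law, the sum of the terms of the second color is distributed as $\xi\sC$ plus an independent variable, where $\xi=\xi_{\kappa/2}$. Conditioning on $\xi$, we get
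$$
\|g_x\|_\infty\le C\,\E\min\Big(\frac D{x\wedge a_0},\frac1\xi\Big).
$$
By \eqref{eq:xi} and dominated convergence,
\begin{equation}\label{eq:oD}
B:=\int_{x\le a_1}x\|g_x\|_\infty\,dL(x)=o(D),\qquad\|g\|_\infty\le\|g_{a_0}\|_\infty=o(D),
\end{equation}
where $o(D)$ refers to $D\to\infty$ and is uniform in $n$.

\paragraph{Step 3: the tails.}
Call a child admissible if $x_u\le a_1$ and $T_u\in\cR_{x_u}$. The terms $\wt Z_u$ of admissible children form a Poisson process with intensity density
$$
\int_{x\le a_1}g_x(-x/\sigma)\,x\sigma^{-2}\,dL(x)\le B/\sigma^2 .
$$
Let $Y^*$ be $\wt z$ plus their sum. Then $g$ is at most the density of $Y^*$ on the event that some admissible child has weight at least $a_0$ and subtree in $\Omega_0$.

The law of $Y^*$ is that of $\wt Y$ conditioned on an event of probability at least $1/2$, so it is tight. Decompose $Y^*$ into $\eta\sC$, the $k$ terms of modulus larger than $1$, and a remainder $S$. By \eqref{eq:conc}, the Poisson variable $k$ has bounded mean. The remainder is tight and infinitely divisible with jumps bounded by $1$, so $\E S^4\le C$.

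Let $|\sigma|\ge4$. If $Y^*=\sigma$ and $|S|\le|\sigma|/2$, then one of the $k+1$ other terms has modulus at least $|\sigma|/(2k+2)$. Integrating over that term first, with Mecke's formula, this case contributes at most $C(1+B)/\sigma^2$ to $g(\sigma)$. If $|S|>|\sigma|/2$, we integrate first over the child with subtree in $\Omega_0$. Its term has intensity density at most $c_0D/a_0$, and removing it changes $S$ by at most $1$. This case contributes at most $CD/\sigma^4$.

For every $R\ge4$ we therefore have
$$
D\le C(1+B)+CD/R^2+R^2\|g\|_\infty .
$$
Choosing $R$ large and using \eqref{eq:oD} shows that $D$ is bounded.\qed

\subsection{Finite $L$}

\paragraph{Step 1: the event.}
We use the reduced tree. Call one of its vertices \emph{good} if $N\le K$, its path has at most $K$ vertices, their weights lie in $[1/K,K]$, and for all $z$ in the upper half-plane with $|z-E_0|\le1/K$,
$$
|z+V_v(z)|\le K\text{ along the path},\qquad|M_z(\sigma)|\le K\text{ for real }|\sigma|\ge K.
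$$
Since $E_0\notin\Lambda$, a vertex is good with probability at least $1-\veps$ when $K$ is large.

Let $(\cR,\Omega)$ be the largest pair of sets of infinite branches with the following properties. A branch in $\cR$ has a good top vertex and a child in $\Omega$. A branch in $\Omega$ lies in $\cR$ and has all its children in $\cR$. In the iteration defining these sets, the failure probabilities $r_j,d_j$ start from $0$ and satisfy
$$
r_{j+1}\le\veps+d_j^2,\qquad d_{j+1}\le\veps+d_j^2+r_j\E N .
$$
For small $\veps$, induction gives $r_j\le2\veps$ and $d_j\le(2+2\E N)\veps$. So $\Omega$ has positive probability. We take $I=\{|E-E_0|<1/(2K)\}$.

\paragraph{Step 2: the bound.}
We normalize the law of an infinite branch to be a probability, and put $D=\|f_\Omega\|_\infty$. This is finite, because on $\Omega$ and for fixed $\eta$ the variable $Z$ stays in a compact subset of the open upper half-plane.

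Let $f_n$ be the density of $\nu_n$. On the event that $N\le K$ and some child is in $\Omega$, the density of $\wt\Sigma$ is at most
$$
D'=K\|f_\Omega*f_n\|_\infty\le K\Big(s+D\int(f_n-s)_+\Big)\qquad\text{for every }s>0.
$$

Given $M$ and $\wt\Sigma=\sigma$, the variable $\wt Z$ has the law of $\wt{M(\sigma)}$. This kernel sends the standard Cauchy law to the law of $\wt{M(i)}$. For good vertices, the latter has density at most $C/(1+y^2)$. Treating $|\sigma|\le K$ in this way, and $|\sigma|>K$ by the bound $|M(\sigma)|\le K$, we find that $\wt Z$ has density at most $C(1+D')/y^2$ on $\cR$, for $|y|\ge2K$.

If $N\le K$ and $\wt\Sigma=\sigma$, then some child has $|\wt Z_u|\ge|\sigma|/K$. On the event that $N\le K$, all children are in $\cR$ and one is in $\Omega$, the density of $\wt\Sigma$ is thus at most $C(1+D')/(1+\sigma^2)$. Applying the kernel once more gives $D\le C(1+D')$, where $C$ depends only on $K$. By \eqref{eq:tv} we can choose $s$ such that $CK\int(f_n-s)_+\le1/2$ for large $n$. Hence $D$ is bounded.\qed

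\section{Mass transport: proofs of Proposition \ref{pr:l2} and Theorem \ref{th:main}}\label{sec:main}

\subsection{Proof of Proposition \ref{pr:l2}}

Let $R=(A-z)^{-1}$ and $\psi_z(v)=R_{vo}$. This entry is $G$ times the product of the factors $-\sqrt{x_u}G_u$ along the path to $v$. For almost every $E\notin\cE\cup\Lambda$ the following properties hold.
\begin{itemize}
\item We have $\sup_\eta\E\Im G(E+i\eta)<\infty$.
\item Almost surely, for every $v$, $\psi_z(v)$ has a finite nonzero limit $\psi(v)$ as $\eta\to0$.
\item Almost surely, $\Im R_{vv}\to0$ for every $v$. This holds at the root, hence everywhere by \eqref{eq:mtp}.
\end{itemize}
We fix such an $E$ and the sequence $\eta_n$ of Proposition \ref{pr:low}.

\paragraph{Step 1: the transport.}
By the Ward identity, $w\mapsto\eta|R_{vw}|^2/\Im R_{vv}$ is a probability vector. Say that a vertex $p$ is \emph{$\delta$-central for $v$} if two components of $T\setminus\{p\}$ not containing $v$ each have mass at least $\delta$ for this vector. Any $k$ such vertices yield $k+1$ disjoint subtrees of mass at least $\delta$, so there are at most $1/\delta$ of them. Thus \eqref{eq:mtp} gives
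\begin{equation}\label{eq:tr}
\E\sum_v\Im R_{vv}\,\IND\{o\text{ is $\delta$-central for }v\}\le\delta^{-1}\E\Im G\le C/\delta.
\end{equation}

\paragraph{Step 2: the mass received by the root.}
Fix $0<a<b$ with $L([a,b])>0$. In \eqref{eq:tr}, keep only the vertices $v$ in branches of weight in $[a,b]$. By Mecke's formula, we may consider $T$ with an extra branch $(x,T')$ attached at $o$, and sum over $v\in T'$. In this step $R$ is the resolvent of the enlarged tree, $Y$, $Z_u$ and $\cC_K$ refer to $T$, and primes refer to $T'$. Thus $R_{oo}=-1/(Y+xG')$.

For $v\in T'$, the resolvent identity reads
$$
R_{vw}=R'_{vw}-\sqrt x\,\psi'_z(v)R_{ow},
$$
with $R'_{vw}=0$ for $w\notin T'$. Put $\ell_v=x|\psi'_z(v)|^2\Im R_{oo}$. By the Ward identity, for each child $u$ of $o$ in $T$,
\begin{equation}\label{eq:two}
\Im R_{vv}\le2\Im R'_{vv}+2\ell_v,\qquad
\eta\sum_{w\in T_u}|R_{vw}|^2=\ell_v\,\frac{\Im Z_u}{\Im(Y+xG')}.
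\end{equation}

Let $K'>0$, and let $\mathcal B_n$ be the event that $b|G'|\le K'$ and $b\Im G'\le K't$. Take $K,\kappa$ from Proposition \ref{pr:low} for the interval $[-K',K']$, and set $4\delta=1/(K(K+K'))$. On $\cC_K\cap\mathcal B_n$, the ratio in \eqref{eq:two} is at least $4\delta$ for two children. If moreover $\Im R'_{vv}\le\ell_v$, then $o$ is $\delta$-central for $v$ and $\Im R_{vv}\ge4\delta\ell_v$.

Condition on $(x,T')$ in $\mathcal B_n$. The variable $x\wt G'$ lies in $[-K',K']$ with probability at least $1/2$. So Proposition \ref{pr:low} gives $\E[\Im R_{oo};\cC_K]\ge\pi\kappa/2$, and hence
$$
\E[\Im R_{oo};\,\cC_K,\ \Im R_{oo}\ge\kappa/2]\ge\kappa.
$$
Inserting this in \eqref{eq:tr}, we obtain
\begin{equation}\label{eq:sum}
\E\Big[\IND_{\mathcal B_n}\sum_{v\in T'}|\psi'_z(v)|^2\,\IND\{\Im R'_{vv}\le a\kappa|\psi'_z(v)|^2/2\}\Big]\le C_{K'}.
\end{equation}

\paragraph{Step 3: conclusion.}
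For each $v$, the last indicator in \eqref{eq:sum} tends to $1$ almost surely. By Fatou's lemma, the sum tends to infinity on the event $\{\|\psi'\|_2=\infty\}$, on which $T'$ is infinite. By Proposition \ref{pr:tight}, $\dP_\infty(\mathcal B_n^c)$ is uniformly small for large $K'$. So \eqref{eq:sum} forces $\psi\in\ell^2$ almost surely.

At each vertex, the equation $(A-z)\psi_z=\delta_o$ passes to the limit. If $c=\infty$, we use here that the contribution of the children of small weight is uniformly negligible, by \eqref{eq:cs} and Proposition \ref{pr:tight}. By essential self-adjointness, $\psi$ is in the domain of $A$ and $(A-E)\psi=\delta_o$. Therefore $\Im G/\eta=\|R\delta_o\|_2^2\le\|\psi\|_2^2$, and
$$
\Gamma_T(E)=\lim_{\eta\to0}|Y|^2\,\Im G/\eta<\infty.\qquad\qed
$$

\subsection{Proof of Theorem \ref{th:main}}

We write $\mu^v$ for the spectral measure of $A$ at $\delta_v$.

\begin{lem}\label{le:av}
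Let $I,\Omega$ be as in Proposition \ref{pr:av}. Let $B$ be a measurable set of pairs $(T,E)$ whose sections $B_T\subset I\setminus\Lambda$ are almost surely Lebesgue-null. Then, almost surely, $\mu_T(B_{T\setminus T_u})=0$ for every child $u$ of the root whose branch is in $\Omega$.
\end{lem}

\begin{proof}
By Mecke's formula, the expected sum of these quantities is $\E\,m_T(B_T)$, where $m_T$ is the measure with Stieltjes transform
$$
-\int_\Omega\big(Y(z)+xG'(z)\big)^{-1}d(L\otimes\dP)(x,T').
$$
The imaginary part of this transform is $\pi$ times an average of $f_\Omega$ against a Cauchy law, so it is at most $\pi\|f_\Omega\|_\infty$. It therefore tends to infinity at no point of $I\setminus\Lambda$, and $m_T$ is absolutely continuous on that set.
\end{proof}

\begin{lem}\label{le:uc}
Let $c<\infty$. Almost surely, for every bounded Lebesgue-null Borel set $S\subset\R\setminus\Lambda$ and every vertex $v$ with parent $p$, $\mu^v(S)=0$ implies $\mu^p(S)=0$.
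\end{lem}

\begin{proof}
Let $A'$ be the operator obtained by removing the edges at $v$, with spectral measures $\mu'^{\,w}$. Let $U$ be the set of $E$ such that $\liminf_\eta\Im G_u(E+i\eta)<\infty$ for all children $u$ of $v$. By Proposition \ref{pr:tight}, each $E\notin\Lambda$ belongs to $U$ almost surely. As $\mu'^{\,p}$ is independent of the subtrees $T_u$, Fubini's theorem gives $\mu'^{\,p}(\R\setminus(U\cup\Lambda))=0$ almost surely. Also $\mu'^{\,u}(S\cap U)=0$ for each child $u$, since $S$ is null.

Assume that $\mu^v(S)=0$, and let $\mathcal H$ be the range of $\IND_S(A)$. For $\phi\in\mathcal H$, both $\phi$ and $A\phi$ vanish at $v$. So $A'$ and $A$ agree on $\mathcal H$, and so do their spectral projections. The vector $\phi_1=\IND_{S\cap U}(A')\phi\in\mathcal H$ vanishes at every child of $v$. From $(A\phi_1)(v)=0$ we get $\phi_1(p)=0$. Finally $\phi(p)=\phi_1(p)$, because $\mu'^{\,p}(S\setminus U)=0$. Hence $\delta_p$ is orthogonal to $\mathcal H$.
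\end{proof}

We now conclude. For almost every $E$, $G(E+i0)$ exists almost surely and is finite and nonzero. Its imaginary part is almost surely zero if $E\notin\cE\cup\Lambda$. If $E\in\cE$, it is $\dP_\infty$-almost surely positive, by the tightness of $\Im G/t$ in $(0,\infty)$. This identifies the absolutely continuous part of $\mu_T$.

Call a Borel set \emph{forbidden} if it is Lebesgue-null and either is contained in $\cE$ or contains no eigenvalue of $A$. It remains to prove that, $\dP_\infty$-almost surely, $\mu_T$ charges no forbidden set. Indeed, \eqref{eq:mtp} then extends all these statements to every $\mu^v$. Countably many of the intervals $I$ of Proposition \ref{pr:av} cover $\R\setminus\Lambda$, and $\Lambda$ is countable and disjoint from $\cE$. So it is enough to consider bounded forbidden subsets of one set $I\setminus\Lambda$.

Let $B$ be the set of pairs $(T,E)$, with $T$ infinite and $E\in I\setminus\Lambda$, such that
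$$
E\in\cE\text{ and }\liminf_\eta\Im Y(E+i\eta)=0,\qquad\text{or}\qquad E\notin\cE\text{ and }\Gamma_T(E)=\infty.
$$
By the above and Proposition \ref{pr:l2}, Lemma \ref{le:av} applies to $B$.

Suppose that the root has two children $u_1,u_2$ with branches in $\Omega$. The trees $T^i=T\setminus T_{u_i}$ are infinite, and for $\mu_T$-almost every $E$ neither $(T^1,E)$ nor $(T^2,E)$ is in $B$. Consider such an $E\in I\setminus\Lambda$. If $E\in\cE$, then $\Im Y$ is bounded below by its counterpart for $T^1$, so $\Im G$ stays bounded. If $E\notin\cE$, then \eqref{eq:rec} gives $\Gamma_T(E)\le\Gamma_{T^1}(E)+\Gamma_{T^2}(E)<\infty$. Thus $\mu_T$ has no singular part in $\cE\cap I$, and is purely atomic on $I\setminus(\cE\cup\Lambda)$. It charges no forbidden subset of $I\setminus\Lambda$.

If $c=\infty$, the probability of having two such children is arbitrarily close to $1$, and we are done. If $c<\infty$, \eqref{eq:mtp} gives the same conclusion for $\mu^v$ at every vertex $v$ with two children in $\Omega$. An infinite tree almost surely contains such a vertex, because its generations grow to infinity. Lemma \ref{le:uc} carries the conclusion from $v$ up to the root.\qed

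\section{Delocalization: proofs of Theorem \ref{th:inf} and Corollary \ref{cor:vec}}\label{sec:inf}

In this section $c=\infty$.

\subsection{The density of states}

If $S$ is a deterministic null set, Lemma \ref{le:av} gives $\mu_T(S)=0$ whenever the root has a branch in $\Omega$. This event has probability arbitrarily close to $1$, so $\mu_L$ is absolutely continuous. For almost every $E$, its density $f(E)$ is the limit of $\E\Im G(E+i\eta)/\pi$, which is the density of $\wt Y$ at $0$. It is positive by Proposition \ref{pr:low}. This proves (i).

\subsection{Small energies}

Suppose that $z_n\to E\in\R$ and $t(z_n)\to0$. By Proposition \ref{pr:tight}, along a subsequence, the pairs $(Y,\Im Y/t)$ of the root and of its children converge in law, jointly with the weights. The limits $(Y,W)$ and $(Y_u,W_u)$ take values in $(\R\setminus\{0\})\times(0,\infty)$. The pairs $(Y_u,W_u)$ are independent copies of $(Y,W)$, independent of the weights. By \eqref{eq:rec}, \eqref{eq:cs} and the bound on $H_a$,
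$$
Y=E-\lim_{a\to0}\sum_{x_u>a}\frac{x_u}{Y_u},\qquad
W\ge W^*:=\sum_u\frac{x_uW_u}{Y_u^2},\qquad
U:=\sum_u\frac{x_u}{W_u}<\infty.
$$

To prove (ii), it suffices to show that this is impossible for $E=0$, since $t(z)$ is then bounded below near $0$. For $E=0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:chiral}
|Y|\le\sum_u\frac{x_u}{|Y_u|}\le\sqrt{UW}.
\end{equation}
Let $(Y',W')$ be an independent copy of $(Y,W)$. Apply Mecke's formula to the sums defining $U$ and $W^*$, each divided by its total. We obtain
$$
1=\int\E\frac x{x+W'U}\,dL(x),\qquad
1=\int\E\frac x{x+W^*Y'^2/W'}\,dL(x)\ge\int\E\frac x{x+W'Y^2/W}\,dL(x).
$$
In the last step we used $W^*\le W$ and exchanged the two copies. Since $Y^2/W\le U$, comparing the two relations forces $Y^2=UW$ almost surely. So \eqref{eq:chiral} is an equality, and all the $Y_u$ have the sign opposite to that of $Y$. This is absurd, as they are infinitely many independent copies of $Y$.

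\subsection{Absence of a localized phase}

Suppose that $E\notin\cE$. Form the above limit along the sequence of Proposition \ref{pr:low}. Then $Y$ has a density $g$, by \eqref{eq:tv}, and for some $K,\kappa>0$,
\begin{equation}\label{eq:lowlim}
\dP(Y\in dy,\ 1/K\le W\le K)\ge\kappa\,dy\quad\text{on }[-2,2].
\end{equation}
Put $F(s,y)=g(y)\,\E[1-e^{-sW}\mid Y=y]$, and let $\phi(s)$ be its essential infimum over $|y|\le1$. The function $\phi$ is concave, and positive for $s>0$ by \eqref{eq:lowlim}. By continuity, outside a single null set of $y\in[-1,1]$ we have $F(s,y)\ge\phi(s)$ for all $s>0$.

Fix $a\in(0,1)$ and write $b_u=x_uW_u/Y_u^2$. The pair $(Y,W)$ is the sum of $\sum_{x_u\ge a}(-x_u/Y_u,b_u)$ and an independent pair with nonnegative second coordinate. Moreover,
$$
1-e^{-sW}\ge\sum_{a\le x_u\le1}(1-e^{-sb_u})\,e^{-s(W-b_u)}.
$$
We apply Mecke's formula and keep the terms with $x_u\le Y_u\le1$, for which $|x_u/Y_u|\le1$. With \eqref{eq:lowlim} and $\kappa'=\kappa e^{-K}$, this gives
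$$
\phi(s)\ge\kappa'\int_{[a,1]}dL(x)\int_x^1\phi(sx/y^2)\,dy\qquad\text{for }s\le1.
$$
Set $k(\tau)=e^{-\tau/2}\phi(e^\tau)$ and substitute $r=\log(x/y^2)$. For $\tau\le0$ we find
$$
k(\tau)\ge\int k(\tau+r)p(r)\,dr,\qquad
p(r)=\frac{\kappa'}2\int_{[a,1]}\sqrt x\,\IND\{|r|\le\log(1/x)\}\,dL(x).
$$
The kernel $p$ is even. Divide by $k(\tau)$, integrate over $\tau\in[-N,0]$, keep only $\tau+r\in[-N,0]$, and symmetrize using $u+1/u\ge2$. This yields $N\ge(N-\log(1/a))\int p$. Letting $N\to\infty$,
$$
\kappa'\int_{[a,1]}\sqrt x\log(1/x)\,dL(x)=\int p\le1.
$$
As $\kappa'$ does not depend on $a$, the integral in (iii) is finite. This completes the proof of Theorem \ref{th:inf}.\qed

\subsection{Proof of Corollary \ref{cor:vec}}

The variable $nP_I(1)$ is the mass given to $I$ by the spectral measure of $A_n$ at $e_1$, divided by the proportion of eigenvalues in $I$. By Theorem \ref{th:inf}(i), it converges in law to $\mu_T(I)/\mu_L(I)$. For almost every $E$, this ratio converges almost surely, as $\eta\to0$, to $\Im G(E+i0)/(\pi f(E))$. By Theorem \ref{th:main}, the limit is zero for almost every $E\notin\cE$ and positive for almost every $E\in\cE$. On $\cE$ the measure $\mu_T$ is purely absolutely continuous, so $\E\Im G(E+i0)=\pi f(E)$ almost everywhere there.\qed

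\end{document}
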